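\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\head}[1]{\medskip\noindent\textit{#1}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Vacancy Induced N\'eel Order at Arbitrarily Small Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has long been predicted that an arbitrarily small concentration of non-magnetic impurities makes a gapped quantum antiferromagnet order. We prove this for weakly coupled spin-$\frac12$ dimers with XXZ exchange, in every dimension $d\ge2$ and for every easy-axis anisotropy $\Delta>1$. The clean system is disordered at all temperatures. With quenched vacancies of any small density $p>0$, it has N\'eel order in the ground state and at low temperature. The ordering temperature lies between $\exp(-Cp^{-1/d})$ and $\exp(-cp^{-1/d})$. The proof is a rigorous strong-disorder decimation, combined with a conservation law which prevents the induced moments from all pairing into singlets. The isotropic point $\Delta=1$ is not covered.
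\end{abstract}

\head{Introduction.}
A quantum antiferromagnet can escape magnetic order by binding its spins into singlets. Experiments show that removing a few of the spins brings the order back. The effect is seen in doped CuGeO$_3$, down to concentrations of about one part in a thousand \cite{Man}, in spin ladders \cite{Az}, and in the dimer compound TlCuCl$_3$ \cite{Oo}.

A standard model consists of sites $x=(u,i)\in\{1,\dots,n\}^d\times\{1,2\}$. The two sites over $u$ form a \emph{dimer} and are joined by a \emph{strong} bond, $J=1$. The sites $(u,i)$ and $(v,i)$ with $|u-v|_1=1$ are joined by a \emph{weak} bond, $J=\lambda$. Each site is vacant with probability $p$, independently, and otherwise carries a spin $\frac12$. The Hamiltonian is
\begin{equation}\label{E:H}
\mathcal H=2\sum_{\langle xy\rangle}J_{xy}\left(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\right),
\end{equation}
summed over bonds with both ends occupied. We write $\langle\cdot\rangle$ for the Gibbs state at inverse temperature $\beta$, and $\E$ for the average over vacancies. The sublattice sign, the staggered spin and the order parameter are
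\[
\epsilon_x=(-1)^{|u|_1+i},\qquad \sigma_x=2\epsilon_xS^3_x,\qquad \mathcal M=\frac1{2n^d}\sum_x\sigma_x ,
\]
with $\sigma_x=0$ at a vacancy. A spin whose dimer partner is missing is an \emph{orphan}.

The accepted explanation of the experiments goes back to Shender and Kivelson \cite{SK} and to Sigrist and Furusaki \cite{SF}. Orphans interact through the gapped background. The interaction decays exponentially but is unfrustrated, so they should order for every $p>0$. Quantum Monte Carlo studies support this \cite{Wes,Ya,RH}. Percolation arguments, which treat the orphans as classical spins, give an ordering temperature of the form $\exp(-cp^{-1/d})$ \cite{II,TS}.

The difficulty is that orphans are not classical. Two of them on opposite sublattices can form a new singlet and drop out. As $p\to0$ the couplings between orphans spread over ever more orders of magnitude, which favours such pairing. It must be shown that the pairing does not continue, scale after scale, until no moments are left. Small $p$ does not make this a perturbative question, because rescaling space by $p^{-1/d}$ removes $p$ from the geometry.

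We resolve the question for every $\Delta>1$ and small $\lambda$. Theorem \ref{T:1} gives order at all small $p$, and Theorem \ref{T:2} gives the matching bound on the ordering temperature. We know of no earlier proof of order induced by quenched, unbiased dilution in a gapped antiferromagnet, at any anisotropy. To place the result, we recall what is known for related systems.

\head{The Clean Antiferromagnet.}
For $p=0$ and small $\lambda$, the model is a weak perturbation of independent dimers and has a unique gapped ground state \cite{Yar}. N\'eel order for uniform couplings is proved by reflection positivity \cite{DLS}, which quenched vacancies destroy.

\head{Antiferromagnets with Disorder.}
Koteck\'y and Lees \cite{KL} proved a staggered ordering of the occupied sites for annealed dilution. Very recently, Mishra and Senthilkumar \cite{MSe} obtained N\'eel order for the spin-$\frac12$ Heisenberg model with nearly uniform couplings in $d\ge3$. There the clean system is already ordered, and strongly dimerized couplings are excluded.

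\head{The Random Transverse Field Ising Model.}
Ordered and disordered ground states of this model are accessible by percolation methods \cite{CKP,AKN}. Its spin-flip rates are independent parameters of the Hamiltonian. In our problem the same neighbours both align an orphan and flip it, and the two effects have almost the same decay length.

\head{Strong-Disorder Renormalization.}
Decimation of the strongest bond \cite{MDH,BL} is the usual heuristic tool. For couplings of both signs it predicts clusters with large moments \cite{WFSL}, and local sublattice imbalance is expected to obstruct a random singlet phase \cite{SF,Liu}. Our proof makes a version of this picture rigorous.

\head{Main Results:}

\begin{thm}\label{T:1}
Let $d\ge2$ and $\Delta>1$. There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0)$ there are $p_0,c,C>0$ with the following property. If $0<p<p_0$, $\beta\ge\exp(Cp^{-1/d})$ and $n\ge Cp^{-1/d}$, then
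\[
\E\langle\mathcal M^2\rangle\ge c\,p^2 .
\]
\end{thm}

\noindent
The couplings are fixed before $p$ is chosen, so there is no critical concentration. The bound is uniform in $\beta$ and therefore holds at zero temperature. Both sublattices are diluted at the same rate, so the order is not a consequence of ferrimagnetism.

\begin{thm}\label{T:2}
Let $d\ge2$, $\Delta\ge1$, and let $\lambda$ be small. There are $p_0,c,C>0$ such that the following holds for all $n$ and all $x=(u,i)$, $y=(v,j)$. If $p=0$, then $0\le\langle\sigma_x\sigma_y\rangle\le4e^{-|u-v|_1}$ for every $\beta$. If $0<p<p_0$ and $\beta\le\exp(cp^{-1/d})$, then
\[
0\le\E\langle\sigma_x\sigma_y\rangle\le C\exp\left(-cp^{1/d}|u-v|_1\right).
\]
\end{thm}

\head{Extensions:}
Two natural extensions are not proved here.

\noindent\texttt{Isotropic exchange:}
Most of the literature above takes $\Delta=1$. Our $\lambda_0$ tends to zero as $\Delta\downarrow1$, and the isotropic problem, with its continuous symmetry, remains open.

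\noindent\texttt{Other hosts:}
The dimer structure is used only to derive the effective model (H1)--(H3) below. The rest of the proof should apply to other unfrustrated hosts whose longitudinal correlation length exceeds the transverse one.

\head{Proofs.}
We first show that, between distant orphans, the background produces alignment at an exponentially higher rate than it exchanges spin. We then decimate the orphans in a cube containing a large but fixed number of them, and show that a group which survives keeps its orientation for a long imaginary time. A variance computation shows that such a group exists. Finally, a Peierls argument joins the groups of overlapping cubes.

\step{Loops and Polymers.}
Rotate one sublattice by $\pi$ about the third axis. Up to a constant, the bond term in \eqref{E:H} becomes $-J[B+(\Delta-1)F]$. Here $F$ projects onto $\sigma_x=\sigma_y$, and $B=|\psi\rangle\langle\psi|$ with $\psi=|{+}{+}\rangle+|{-}{-}\rangle$ in the $\sigma$ basis.

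The Poisson expansion of $e^{-\beta\mathcal H}$ \cite{AN,Ue} now reads as follows. On each bond, over the time circle of length $\beta$, place \emph{bars} at rate $J$ and \emph{ties} at rate $(\Delta-1)J$. Both are called \emph{links}. A piecewise constant function $\sigma_x(t)=\pm1$ is \emph{compatible} with a configuration $\omega$ of links if:
\begin{itemize}\itemsep0pt
\item $\sigma_x$ jumps only at bars on bonds containing $x$;
\item the two spins at a link agree just before it, and also just after it.
\end{itemize}
These rules divide space-time into $N(\omega)$ clusters, each with a free sign. Let $\mu$ be the Poisson law reweighted by $2^{N(\omega)}$, and give the clusters independent fair signs. Then $\sigma(t)$ has, for each $t$, the law of the operators $\sigma_x$ in the Gibbs state.

We use two standard facts. The first is the insertion (Mecke) formula
\begin{equation}\label{E:Mecke}
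\mu\Big[\sum_{\Xi\subset\omega}\Phi(\Xi,\omega\setminus\Xi)\Big]
=\int d\Xi\;\mu\Big[2^{N(\omega\cup\Xi)-N(\omega)}\,\Phi(\Xi,\omega)\Big],
\end{equation}
where $\Xi$ runs over tuples of distinct links and $d\Xi$ includes their rates. The second is stochastic domination \cite{GK}; see \cite{BU} for its use in a loop model. Adding one link changes $N$ by at most one. Hence, given all other links, those of any prescribed type in any prescribed region dominate a Poisson process of half their rate, and are dominated by one of twice their rate. In particular, the weak links touching a dimer have intensity at most $\kappa\lambda$, where $\kappa=8d\Delta$.

Fix a box of dimers. The strong bars cut each intact dimer of the box into time intervals, called \emph{cells}. A \emph{polymer} $P$ is a maximal set of cells connected by weak links, together with all links touching these cells. Its \emph{size} $|P|$ is its number of weak links, and its \emph{length} $\ell(P)$ is the total duration of its cells. A weak link from a cell to an orphan $x$ of the box is a \emph{terminal at $x$}. A weak link from a cell to a site outside the box is a \emph{terminal at $\partial$}. A cell touched by no weak link is \emph{isolated}. An isolated cell bounded by bars is a cluster by itself.

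We condition on all links not touching the box, and reveal polymers one at a time. At each stage the unrevealed links still have the Poisson law reweighted by $2^N$. Both facts above therefore hold for these conditional measures, and so does the next lemma.

\begin{lem}\label{L:poly}
For small $\lambda$, the polymer through a given unrevealed point satisfies $\mu[e^{|P|+\ell(P)/8}]\le4$.
\end{lem}

\begin{proof}
Deleting strong bars and adding weak links enlarges polymers. We may thus take these to be independent Poisson processes, of rates $\frac12$ and at most $\kappa\lambda$ per dimer. The exploration is then dominated by a branching process. An individual has a length $\ell$, the sum of two exponential variables of rate $\frac12$, and a Poisson$(\kappa\lambda\ell)$ number of children. If $4e\kappa\lambda\le\frac18$, the bound $4$ is preserved by induction on the number of generations, since $\mathrm E\,e^{\ell/8+4e\kappa\lambda\ell}\le \mathrm E\,e^{\ell/4}=4$.
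\end{proof}

Say that a polymer \emph{covers} $(x,t)$ if it has terminals at the orphan $x$ at times $t-s'$ and $t+s$, with $0<s,s'\le\beta/4$. Its length is then at least $s$. Applying \eqref{E:Mecke} to the later terminal gives
\begin{equation}\label{E:cover}
\mu\big(\text{an unrevealed polymer covers }(x,t)\big)\le\kappa\lambda\int_0^\infty4e^{-s/8}\,ds=32\kappa\lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:2}]
The correlation is the probability that $(x,0)$ and $(y,0)$ lie in one cluster. For $p=0$, apply Lemma \ref{L:poly} to the whole system.

For $p>0$, tile space by cubes of side $l=\lfloor c'p^{-1/d}\rfloor$. Call a cube bad if its concentric triple contains a vacancy, or if a polymer of the triple meets the cube and has size at least $l$. The first event has probability at most $2(3c')^d$. The expected number of cells over the cube is at most $l^d(1+2\beta)$. So, given all links not touching the triple, the second event has probability at most $4l^d(1+2\beta)e^{-l}$. Both bounds are small when $c'$ and $p$ are small and $\beta\le e^{l/2}$.

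A cluster meeting a cube that is not bad stays inside its triple. A long cluster therefore requires a long path of bad cubes, and counting paths finishes the proof.
\end{proof}

\step{Calculations in One Cube.}
From now on $\Delta>1$. Define $r\asymp p^{-1/d}$ by $p=1-\exp(-r^{-d}/2)$. Let $\Pi$ be a unit-rate Poisson process in $\R^d$ with independent fair signs $\epsilon_x$. Each $x\in\Pi$ vacates the site of sign $-\epsilon_x$ in the dimer $\lfloor rx\rfloor$. This produces the correct law of vacancies.

Fix a cube $\Lambda\subset\R^d$ with $V=\Pi\cap\Lambda$ nonempty. We work in the box of dimers $u$ with $u+[0,1)^d\subset r\Lambda$. Almost surely there is $\eta>0$ such that, for large $r$, the points of $V$ give orphans of signs $\epsilon_x$ which are at least $2\eta r$ from the boundary and differ by at least $2\eta r$ in every coordinate. We identify these orphans with $V$. A polymer is \emph{long} if its size is at least $\eta r$. Until the end of Lemma \ref{L:dyn}, $V$ is fixed and $r\to\infty$. All estimates are uniform in the exterior links and in the position of $r\Lambda$ relative to the lattice.

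Distances will be measured by
\[
\|x\|=\sum_{i=1}^d|x_i|\log\frac{|x_i|}{\lambda|x|_1},\qquad
\delta(x,y)=\|x-y\|,\qquad \delta(x,\partial)=\inf_{y\notin\Lambda}\|x-y\| .
\]
The function $\|\cdot\|$ is continuous and homogeneous, and $|x|_1\le\|x\|\le|x|_1\log(1/\lambda)$ for small $\lambda$. No triangle inequality is needed.

We explore a time interval $[0,T]$ with $\beta\ge2T$, where $T$ is a multiple of $r^2$, exponentially large in $r$, to be fixed later. \emph{Slot} $0$ consists of the polymers meeting time $0$. Slot $j\ge1$ consists of the remaining polymers meeting $((j-1)r^2,jr^2]$. The last nine tenths of this interval form the \emph{interior} of the slot. A slot \emph{overflows} if it has more than $r^{d+3}$ polymers, or a polymer of length at least $r^2/10$. By domination and Lemma \ref{L:poly}, this has conditional probability at most $e^{-cr^2}$. With probability tending to one, no slot overflows.

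Two structures matter.
\begin{itemize}
\item A \emph{channel} between distinct $x,y\in V\cup\{\partial\}$ is a path of weak bars through distinct cells, from a terminal at $x$ to a terminal at $y$. We require that each cell on the path either touches a further weak link, or has no strong tie between its two bars.
\item A \emph{bridge} between $x,y\in V$ is a polymer, lying in the interior of its slot, whose weak links form exactly one path from $x$ to $y$ through distinct cells, beginning with a tie.
\end{itemize}
A bridge contains no channel. It forces $\sigma_x$ and $\sigma_y$ to agree at its terminals. Indeed, the two spins of a dimer agree at both ends of a cell, so $\sigma$ cannot jump at exactly one weak link of a cell. Starting from the tie, we see that it jumps at no weak link of the bridge.

Let $X_j$ be the maximum of $\sum_i\delta(x_i,y_i)$ over families of channels in slot $j$ with disjoint cells, where $x_i,y_i$ are the ends of the channels. Let $Y_j$ be the total size of the long polymers in the slot. For a number $\rho>1$, put
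\[
U_j=\max\{\rho X_j,\;Y_j/(4r)\}
\]
if the slot has a channel and does not overflow, and $U_j=0$ otherwise. Thus $U_j=0$ or $U_j\ge u_0:=\rho\min\delta$.

Call $j$ an \emph{$xy$-slot} if it does not overflow, its only long polymer is a bridge between $x$ and $y$, and no polymer of the slot covers either terminal of this bridge. For different pairs $\{x,y\}$ these events are disjoint, and they imply $U_j=0$.

\begin{lem}\label{L:slot}
For small $\lambda$ there is $\rho=\rho(d,\Delta,\lambda)>1$ such that, for large $r$ and given any earlier slots without overflow,
\[
\mu(U_j\ge u)\le e^{-ru}\quad(u\ge u_0),\qquad\quad \mu(j\text{ is an $xy$-slot})\ge e^{-r\delta(x,y)} .
\]
\end{lem}

\begin{proof}
\emph{Channels.} Apply \eqref{E:Mecke} to the bars $\Xi$ of $k$ channels with disjoint cells. Consecutive bars of a channel delimit a time interval $I_i$ on a dimer. These intervals must lie in distinct cells of $\omega$. Let $S$ index the cells that are isolated in $\omega$, and $S^c$ the others. Insert the bars in order along each channel. A bar entering an isolated cell lowers $N$ by one, and any other bar raises it by at most one. So
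\[
2^{N(\omega\cup\Xi)-N(\omega)}\le 2^{k}\,2^{-|S|}\,2^{|S^c|}.
\]

For $i\in S$ there is no strong link in $I_i$. Adding strong links there multiplies the weight $2^N$ by exactly $2$ per bar and $1$ per tie, and does not affect the other cells. Summing over all such additions, we find that the required event for $\omega$ has probability at most
\[
\mu(E)\prod_{i\in S}e^{-(\Delta+1)|I_i|}.
\]
Here $E$ is the event that the $I_i$, $i\in S^c$, lie in distinct non-isolated cells.

A weak link touches at most two cells. On $E$ we can therefore assign distinct weak links to at least half of the cells in $S^c$. Apply \eqref{E:Mecke} to these links. The intervals $I_i$, extended to the times of the assigned links, are disjoint and contain no strong bar. By domination this costs a factor $e^{-1/2}$ per unit length. Summing over the choice of cells and integrating over the times gives
\[
\mu(E)\le\prod_{i\in S^c}2\sqrt{\kappa\lambda}\,(|I_i|+4)\,e^{-|I_i|/2}.
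\]

After summing over $S$, a cell whose two bars are a time $t$ apart contributes at most
\[
\phi(t)=\tfrac12e^{-(\Delta+1)|t|}+4\sqrt{\kappa\lambda}\,(|t|+4)e^{-|t|/2}.
\]
Two weak bonds join neighbouring dimers, so the weight per step is
\[
\omega_0=2\lambda\int\phi=\lambda\Big(\frac2{\Delta+1}+O(\sqrt\lambda)\Big).
\]
The time of the first bar gives a further factor at most $2r^2$ per channel.

To sum over walks with displacement $v$, say with all $v_i\ge0$, tilt each step using $e^{\theta_i}=1+(1-4d\omega_0)v_i/(\omega_0|v|_1)$. Then $2\omega_0\sum_i\cosh\theta_i\le1-2d\omega_0$, and so
\[
\sum_{\text{walks }0\to v}\omega_0^{\,\#\text{steps}}\le\frac{e^{-\theta\cdot v}}{2d\omega_0}
\le\frac1{2d\omega_0}\Big(\frac{\omega_0}{\lambda(1-4d\omega_0)}\Big)^{|v|_1}e^{-\|v\|}.
\]
The ratio in brackets is less than one for small $\lambda$, because $\Delta>1$. Hence there is $\rho_1=\rho_1(d,\Delta,\lambda)>1$ such that channels with disjoint cells and ends $x_i,y_i$ occur, without overflow, with probability at most $\prod_ie^{-\rho_1r\delta(x_i,y_i)}$. The choice of $\rho_1$ absorbs rounding errors and polynomial factors, including the sum over exit points for $\partial$.

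Take $1<\rho<\rho_1$. Summing over families, the event $\rho X_j\ge u$ contributes at most
\[
e^{-ru}\sum_{k\ge1}\Big(\sum_{x\ne y}e^{-(\rho_1-\rho)r\delta(x,y)}\Big)^k=o(1)\,e^{-ru}.
\]
By Lemma \ref{L:poly}, applied to at most $r^{d+3}$ successive polymers, the event $Y_j\ge4ru$ contributes at most $e^{-2ru}(1+4e^{-\eta r/2})^{r^{d+3}}\le2e^{-2ru}$. This proves the first bound.

\emph{Bridges.} Let $v$ be the displacement between the two orphans and $m=|v|_1$. By Stirling's formula there are at least $r^{-C}\lambda^{-m}e^{-\|v\|}$ shortest lattice paths between them. A fraction $o(1)$ of these meet a third orphan, since the first coordinate of a random shortest path at the relevant step is hypergeometric with variance of order $r$.

Insert links along one of the remaining paths. Start with a tie near the middle of the slot, and keep successive time differences at most $M=\lambda^{-1/2}$. On each intermediate dimer we ask three things of $\omega$: no weak link within time $M$ of $I_i$; no strong bar in $I_i$; and a strong bar within time $M$ on each side of $I_i$. By domination, applied in this order, the probability is at least
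\[
\prod_ie^{-3\kappa\lambda M}e^{-2|I_i|}(1-e^{-M/2})^2 .
\]
The insertion then creates a bridge of length $O(r)$, and each inserted link costs at most a factor $2$ in \eqref{E:Mecke}. Links between intact neighbouring dimers have total rate $2\Delta\lambda$. So the weight per step is at least $\Delta\lambda\chi$, where
\[
\chi=(1-e^{-2M})\,e^{-3\kappa\lambda M}(1-e^{-M/2})^2 .
\]
For small $\lambda$ we have $\Delta\chi>1$. The expected number of these bridges is thus at least $r^{-C}(\Delta\chi)^me^{-\|v\|}\ge2e^{-r\delta(x,y)}$.

Condition on the presence of one such bridge. By Lemma \ref{L:poly} and \eqref{E:cover}, the other requirements of an $xy$-slot hold with probability at least $1-64\kappa\lambda-o(1)\ge\frac12$. They make the bridge unique, and the second bound follows.
\end{proof}

\step{An Effective Model.}
By Lemma \ref{L:slot} and a quantile coupling, we can construct independent uniform variables $\xi_j\in[0,1]$ with two properties, valid until the first overflow. First,
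\[
U_j\le r^{-1}\log(1/\xi_j)\,\mathbf 1\{\xi_j\le e^{-ru_0}\}.
\]
Second, $j$ is an $xy$-slot whenever $\xi_j$ lies in a fixed interval of length $e^{-r\delta(x,y)}$. These intervals are disjoint subsets of $[\frac12,1]$. From now on $U_j$ denotes the right side above, and ``$xy$-slot'' refers to the event for $\xi_j$.

Suppose there is no overflow, and let $\sigma$ be any function on the box that is compatible with the links touching it. Let $a_x(j)\in\Z$ be $\sigma_x(0)$ plus the jumps of $\sigma_x$, after time $0$, at terminals of polymers in slots $0,\dots,j$.

Connect cells by those weak bars at which $\sigma$ jumps. At such a bar, $\epsilon\sigma$ has opposite jumps at the two ends. The sum of $\epsilon\sigma$ over a dimer vanishes at both ends of a cell. Hence each resulting component changes $\epsilon\sigma$ at its terminals by a vector $\nu$ on $V\cup\{\partial\}$ with zero sum.

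Any two points in the support of $\nu$ are joined by a channel inside the component. To see this, take a self-avoiding path of cells between them. If a cell of the path has no further weak link, then its two spins disagree between the two jumps, which excludes a strong tie there.

In particular, a polymer without a channel produces no net jump at any orphan. Therefore
\begin{equation}\label{E:actual}
\sigma_x(t)=a_x(j)\quad\text{if $U_j=0$, $t$ is in the interior of slot $j$, and no polymer of slot $j$ covers $(x,t)$.}
\end{equation}

Write $\diam\nu$ for the largest value of $\delta$ between points of the support of $\nu$, and set $\theta=1/(16\log(1/\lambda))$. The sequence $a$ has the following properties.
\begin{itemize}
\item[(H1)] In an $xy$-slot, $a_x(j)=a_y(j)$.
\item[(H2)] The vector $\epsilon_x(a_x(j)-a_x(j-1))$ is the restriction to $V$ of a finite sum of nonzero zero-sum vectors $\nu$, with $\rho\sum_\nu\diam\nu\le U_j$.
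\item[(H3)] If $f(\partial)=0$ and $|f(x)-f(y)|\le\delta(x,y)$ on $V\cup\{\partial\}$, then $\sum_xf(x)\epsilon_xa_x$ changes by at most $U_j/\theta$ in slot $j$.
\end{itemize}
The first two follow from the preceding discussion. For (H3), extend $f$ to the dimers, with value zero outside the box and Lipschitz constant $2\log(1/\lambda)/r$. By the same conservation law, the change is a sum over the weak bars of long polymers, each contributing at most $4\log(1/\lambda)/r$. There are at most $Y_j\le4rU_j$ such bars when the slot has a channel.

We call any integer-valued sequence satisfying (H1)--(H3) a \emph{history}.

\step{Decimation.}
We now define a procedure that depends only on the signed set $V$ and on $\Lambda$. Its first stage is a variant of the decimations in \cite{MDH,WFSL}, and resembles the moat-growing algorithm of Goemans and Williamson \cite{GW}. Its second stage is close to the cumulative merging of M\'enard and Singh \cite{MSi}.

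Put $b=\rho^{1/5}$ and $z_k=b^k$ for $k\in\Z$. The \emph{charge} of a set $D\subset V$ is $Q_D=\sum_{x\in D}\epsilon_x$. At level $k$ there are disjoint \emph{active} groups, \emph{inert} groups, and a boundary group $\partial_k\ni\partial$. There are also effective distances $\delta_k$ between the active groups and $\partial_k$. We start at any level $k_0$ with $z_{k_0}<\min\delta$, with active singletons and $\delta_{k_0}=\delta$.

\emph{First stage.} Join two groups if $\delta_k\le z_{k+1}$, and form the connected components. Let $\delta'$ be the least value of $\delta_k$ between members of two components. The component of $\partial_k$ becomes $\partial_{k+1}$. Any other component becomes inert if its charge is zero, and active otherwise. Set
\begin{equation}\label{E:RG}
\delta_{k+1}(D,D')=z_k+\min\sum_{i=1}^m\big(\delta'(D_{i-1},D_i)-z_k\big).
\end{equation}
The minimum is over chains $D=D_0,\dots,D_m=D'$ of distinct components whose intermediate members have just become inert.

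Unwinding \eqref{E:RG} gives a \emph{route}: a sequence of hops between points, from $D$ to $D'$, in which each hop but the last ends in the inert group where the next begins. Put $Z_k=\sum_{i<k}z_i$. Induction on $k$ gives
\begin{equation}\label{E:route}
\sum_{\text{hops of the optimal route}}(\delta-Z_k)_+\;\le\;\delta_k(D,D')\;\le\sum_{\text{hops of any route}}\delta .
\end{equation}

\emph{Second stage.} At a level $k_*>k_0$, give each active group the weight $z_{k_*}|Q_D|$. From then on weights add under merging. At each step $k\to k+1$ we form components of the active groups alone, ignoring the boundary, and put $\delta_{k+1}=\delta'$. A component remains active, whatever its charge, if its weight is at least $G_{k+1}$. Otherwise it is discarded. The thresholds are
\[
G_k=G\max\{1,(Az_k/G)^{3/2}\},\qquad\text{where } G\ge Az_{k_*+1}.
\]
The parameters $k_*$ and $G$ are chosen in Lemma \ref{L:hub}. To fix $A$, put $\alpha=\theta(b^{-1}-b^{-3})/4$. Since $G_k\ge Az_k$ and $\sum_kz_k/G_k\le C(b)/A$, we can choose $A\ge1$, depending only on $b$ and $\alpha$, so that
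\begin{equation}\label{E:A}
\sum_kz_{k+2}/G_k\le\alpha,\qquad \alpha G_k\ge z_{k+4}.
\end{equation}

In both stages, distinct active groups $D\ni x$ and $D'\ni y$ satisfy
\begin{equation}\label{E:sep}
z_k<\delta_k(D,D')\le\delta(x,y).
\end{equation}
If $\Lambda$ has side $L$, we stop at the first level $K$ with $z_K\ge dL\log(1/\lambda)$. We take $L$ so large that $K>k_*$. At most one active group remains. If there is one, we call it the \emph{hub}.

Let $\tau_{k_0}=1$. For $k>k_0$, let $\tau_k$ be the power of two in $[r^2e^{rz_k},2r^2e^{rz_k})$. We use $\tau_K$ slots, so that $T=r^2\tau_K$, and divide them into nested \emph{$k$-blocks} of $\tau_k$ consecutive slots.

\begin{lem}\label{L:dyn}
Suppose $V$ has a hub $H$. With probability tending to one as $r\to\infty$, there is a set $\mathcal J$ of $(1-o(1))\tau_K$ slots, all with $U_j=0$, such that every history is constant on $H\times\mathcal J$.
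\end{lem}

\begin{proof}
Constants in this proof may depend on $V$, but not on $r$.

\emph{1. Costly events are sparse.} For a nonempty set $W=\{j_1<\dots<j_m\}$ of slots with $U_j>0$, put
\[
U(W)=\sum_{j\in W}U_j,\qquad\gamma(W)=\frac1r\sum_{i<m}\log(j_{i+1}-j_i),\qquad\cost W=\frac{U(W)}b-\gamma(W).
\]
The expectation of $e^{rU_j/b}\mathbf 1\{U_j>0\}$ is at most $e^{-cr}$. Summing over the first slot and the gaps,
\[
\mathrm E\sum_We^{r\cost W}\le\tau_K\sum_{m\ge1}\big(e^{-cr}(1+\log\tau_K)\big)^m=o(\tau_K).
\]
So, with probability tending to one, $\cost W\le z_{K+1}$ for all $W$. We condition on a sequence $(U_j)$ with this property.

A \emph{$k$-witness} is a set of cost at least $z_{k+4}$. Suppose that $m$ disjoint intervals, all within $\tau_{k+2}$ consecutive slots, each contain a $k$-witness. The union of these witnesses costs at least $m(z_{k+4}-z_{k+3})$. Hence $m\le C$.

Call a $k$-block \emph{quiet} if it contains no $(k-1)$-witness. Then all but $C$ of the $k$-blocks in any $(k+1)$-block are quiet. The single $K$-block is quiet, and a $k_0$-block $\{j\}$ is quiet exactly when $U_j=0$.

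\emph{2. Changing an active group requires a witness.} Given a history, call a slot \emph{$k$-clean} if $a$ is then constant on each active or inert group of level at most $k$. Consider the property
\[
(\mathrm P_k)\qquad\text{for each $i\le k$, every $i$-block contains an $i$-clean slot.}
\]
A \emph{$k$-move} is an interval $(s,t]$ between consecutive $k$-clean slots. It is \emph{nontrivial} if $a(s)$ and $a(t)$ differ on an active group of level $k$. We claim that, under $(\mathrm P_k)$, each nontrivial $k$-move contains a $k$-witness.

Define $W$ recursively. For a nontrivial $k_0$-move, it is the single slot of the move. For a nontrivial $(k+1)$-move, it is the union of the sets $W_1,\dots,W_m$ belonging to its nontrivial $k$-moves. The move lasts at most $2\tau_{k+1}\le e^{rz_{k+2}}$ slots, so
\begin{equation}\label{E:gaps}
\gamma(W)\le\sum_i\gamma(W_i)+(m-1)z_{k+2}.
\end{equation}

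For $k\le k_*$ we prove the following by induction. The changes of $\sum_{x\in D}\epsilon_xa_x$, over the active groups $D$, are given by a sum of nonzero zero-sum vectors $\nu$ on the active groups and $\partial_k$, and
\begin{equation}\label{E:inv}
b^{-2}\gamma(W)+z_{k-1}+\sum_\nu(\diam_k\nu-z_{k-1})\le U(W)/\rho .
\end{equation}
Here $\diam_k$ refers to $\delta_k$. The list of vectors is nonempty, because active groups have nonzero charge. At level $k_0$, \eqref{E:inv} follows from (H2).

For the inductive step, note that \eqref{E:inv} stays true when $z_{k-1}$ is replaced by $z_k$, since the list is nonempty. Add these inequalities for $W_1,\dots,W_m$ and use \eqref{E:gaps}:
\[
b^{-2}\gamma(W)+z_k+\sum_\nu(\diam_k\nu-z_k)\le U(W)/\rho .
\]
Every term of the sum is positive. Push each $\nu$ forward to the components, and drop those that vanish. Call two vectors adjacent if their supports share a newly inert component. Replace each connected class by its sum $\nu'$, again dropping zeros.

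The vector $\nu'$ vanishes on each newly inert $D$. Indeed, all vectors whose support contains $D$ lie in one class, and $\sum_{x\in D}\epsilon_xa_x=0$ at both ends of the move. Two points of the support of $\nu'$ are joined by a chain as in \eqref{E:RG} which uses each vector of the class at most once. Hence
\[
\diam_{k+1}\nu'-z_k\le\sum_{\nu\text{ in the class}}(\diam_k\nu-z_k),
\]
which gives \eqref{E:inv} at level $k+1$.

Since $\diam_k\nu>z_k$ and $\rho=b^5$, \eqref{E:inv} implies $\gamma(W)+z_{k+2}\le b^{-3}U(W)$. In particular $U(W)\ge z_{k+5}$, and
\begin{equation}\label{E:cost}
\cost W\ge z_{k+2}+(b^{-1}-b^{-3})\,U(W)\ge z_{k+4}.
\end{equation}
This proves the claim for $k\le k_*$.

For $k\ge k_*$, let $w$ be the total weight of the active groups on which $a$ changes during the move. Take first $k=k_*$. Put $f=0$ on $\partial_k$ and $f=\pm z_k/2$ on each active group $D$, with the sign of the change in $\sum_{x\in D}\epsilon_xa_x$. Consider the shortest-path distance generated by $\delta$ when all groups are contracted to points. By \eqref{E:route} and $\delta_k>z_k$, the function $f$ is $1$-Lipschitz for this distance, so it has a $1$-Lipschitz extension to the inert groups.

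A trivial move of level at most $k_*$ leaves $\sum_xf(x)\epsilon_xa_x$ unchanged, because inert groups contribute zero at its two ends. So the entire change, which is at least $w/2$, comes from the slots of $W$. By (H3), $U(W)\ge\theta w/2$, and \eqref{E:cost} gives
\[
\cost W\ge z_{k_*+2}+2\alpha w .
\]

By \eqref{E:gaps}, $\cost W-z_{k+2}\ge\sum_i(\cost W_i-z_{k+2})$ at every step. Also $w\le\sum_iw_i$, and $w_i\ge G_k$ when $k>k_*$. By induction, for $k>k_*$,
\[
\cost W\ge\alpha_kw,\qquad\text{where }\ \alpha_{k_*+1}=2\alpha,\quad\alpha_{k+1}=\alpha_k-z_{k+2}/G_k .
\]
By \eqref{E:A}, $\alpha_kw\ge\alpha G_k\ge z_{k+4}$. This proves the claim at all levels.

It follows that, in an interval with no $k$-witness, each active group of level $k$ has the same value at all $k$-clean slots. Under $(\mathrm P_{k+1})$, every $k$-clean slot of a quiet $(k+1)$-block is therefore $(k+1)$-clean.

\emph{3. Bridges align the groups.} We prove two statements by induction on $k$.
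\begin{itemize}
\item[(i)] With probability tending to one, all histories satisfy $(\mathrm P_k)$.
\item[(ii)] Let $I$ be a quiet $k$-block, and let $D\ne D'$ be active at level $k$. There is an event depending on $(\xi_j)_{j\in I}$, of probability at least $c\tau_ke^{-r\delta_k(D,D')}$, on which every history satisfying $(\mathrm P_k)$ has the same value on $D$ and $D'$ at the $k$-clean slots of $I$.
\end{itemize}
At level $k_0$, (i) is trivial and (ii) is (H1). Given $(U_j)$, events in disjoint blocks remain independent.

By Step 1, each $(k+1)$-block has a stretch which contains no $k$-witness and contains at least $c\tau_{k+1}/\tau_k$ quiet $k$-blocks. Let $D,D'$ be active with $\delta_k(D,D')\le z_{k+1}$. The probability that their event in (ii) fails in all these blocks is at most
\[
\exp(-c\tau_{k+1}e^{-rz_{k+1}})\le e^{-cr^2}.
\]
There are only $e^{O(r)}$ blocks, so with probability tending to one this happens for no pair and no block. Values do not change between the $k$-clean slots of the stretch. These slots are therefore $(k+1)$-clean, which proves (i).

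For (ii), take the chain attaining \eqref{E:RG}; in the second stage it has $m=1$. Split the quiet $(k+1)$-block into $m$ comparable stretches. In the $i$th stretch, ask for at least one level-$k$ event for the pair attaining $\delta'_i=\delta'(D_{i-1},D_i)$. Values are constant at the $k$-clean slots of the block and agree within each $D_i$, so these events force agreement along the whole chain. As $\delta'_i>z_{k+1}$, their joint probability is at least
\[
c\prod_{i=1}^m\tau_{k+1}e^{-r\delta'_i}\ge c\,\tau_{k+1}e^{-r\delta_{k+1}(D,D')} .
\]

Finally, let $\mathcal J$ consist of the slots whose blocks are quiet at every level. By Step 1 it has $(1-o(1))\tau_K$ elements. By Step 2 they are all $K$-clean, and the hub has the same value at all of them.
\end{proof}

\step{Why a Hub Survives.}
Neutral groups carry away no charge, so the mean square charge per unit volume is conserved by decimation. This is the reasoning behind the low-temperature Curie law of \cite{SF}, and behind the slow decay of two-species annihilation \cite{TW}. We use it to force the appearance of heavy groups.

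\begin{lem}\label{L:hub}
There are $k_*$ and $G$, depending only on $d,\Delta,\lambda$, with the following property. Let $\Lambda$ be a cube of side $L$, and $\Lambda'$ its translate by $L/2$ along an axis. With probability tending to one as $L\to\infty$, both cubes have hubs, and the hubs intersect.
\end{lem}

\begin{proof}
\emph{Losses in the second stage.} The first step of this stage keeps the components of weight at least $G$. Afterwards, weight is lost only at levels $k$ with $Az_k>G$. The components formed at level $k\le K$ are $z_k$-separated, so there are at most $C(L/z_k)^d$ of them. As $d>3/2$, the total weight lost after the first step is at most
\begin{equation}\label{E:loss}
\sum_{k:\,Az_k>G}C(L/z_k)^d\,G_k\le C_1L^dG^{1-d}.
\end{equation}
The constant $C_1$ does not depend on $k_*$ or $G$.

\emph{The first stage in infinite volume.} Say that level $k$ \emph{stabilizes} if the following holds almost surely, for every $x\in\Pi$ and $t<\infty$. In all cubes containing a large enough ball around $x$, the level-$k$ group of $x$ is the same, and is not $\partial_k$. If this group is active, then the groups within $\delta_k$-distance $t$ of it are also the same, at the same distances, and do not include $\partial_k$. Stabilization defines a translation-covariant, locally finite system of finite groups on $\Pi$.

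Choose $k_1$ so negative that, with $Z=Z_{k_1+1}$, the graph joining points of $\Pi$ with $\delta\le2Z$ has only finite components. Call these islands. By \eqref{E:route}, all mergers up to level $k_1$ are decided within single islands. Also by \eqref{E:route}, an optimal route with $\delta_{k_1}\le t$ has at most $t/Z$ hops between islands, each of length at most $t+Z$. So level $k_1$ stabilizes.

Suppose level $k$ stabilizes, and the graph $\{\delta_k\le z_{k+1}\}$ on its active groups has only finite components. Then level $k+1$ stabilizes, since a chain in \eqref{E:RG} of value at most $t$ has at most $t/(z_{k+1}-z_k)$ steps, each with $\delta'\le t$.

For a level that stabilizes, write $\dens_k(F;E)$ for the sum per unit volume of $F(D)$ over the active groups satisfying $E$. By ergodicity this is deterministic. Let $s(D)\le\infty$ be the sum of $|Q_{D'}|$ over the component of $D$ in the graph $\{\delta_k\le z_{k+1}\}$.

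\emph{Heavy components exist.} Suppose, for a contradiction, that every level $k\ge k_1$ that stabilizes satisfies
\begin{equation}\label{E:light}
\dens_k(|Q|;\,s\ge q)\le7C_1z_k^{-d}q^{1-d}\qquad\text{for all }q\ge Ab .
\end{equation}
Letting $q\to\infty$ shows that infinite components have density zero, and hence do not occur. By induction, all levels stabilize.

Reversing all signs in one active group of level $k$ changes no group and no distance up to that level. This is because the procedure only tests for zero charge, on sets that lie inside the group or are disjoint from it. Thus multiplying the charges of the active groups by independent fair signs preserves the joint law of groups, distances and charges. This holds in every cube, and therefore in the limit. Consequently, cross terms cancel: for any $q$, the density of $Q^2$ over components with $s\le q$ equals $\dens_k(Q^2;s\le q)$.

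Let $q_k=R^{k-k_1}$ with $R\ge Ab$, and put $g_k=\dens_k(Q^2;|Q|\le q_k)$. Islands consisting of one point give $g_{k_1}>0$. Neutral components contribute nothing to $Q^2$, so \eqref{E:light} gives
\[
g_{k+1}\ge\dens_k(Q^2;s\le q_{k+1})\ge g_k-q_k\dens_k(|Q|;s>q_{k+1})\ge g_k-\frac{7C_1}{R}\,z_k^{-d}.
\]
For $R$ large it follows that $g_k\ge g_{k_1}/2$ for all $k$.

On the other hand, groups with $|Q|<Ab$ contribute at most $Cz_k^{-d}$ to $g_k$, by \eqref{E:sep}. For $q\ge Ab$, those with $q\le|Q|<2q$ contribute at most $14C_1z_k^{-d}q^{2-d}$, by \eqref{E:light}. Since $d\ge2$, summing over dyadic $q\le q_k$ gives
\[
g_k\le Cz_k^{-d}(1+\log q_k)\longrightarrow0 .
\]
This is a contradiction.

\emph{Conclusion of the proof.} So \eqref{E:light} fails for some $q\ge Ab$, at a level $k_*$ that stabilizes. Put $G=z_{k_*}q$. The groups lying in components of weight at least $G$ then have weight density greater than $7C_1G^{1-d}$. Each such group, and enough of its component to reach weight $G$, is found correctly in every cube containing a ball of some finite radius around it. We may bound this radius by a large constant and keep the strict inequality.

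The volume of $\Lambda\cap\Lambda'$ is $L^d/2$. By the ergodic theorem, with probability tending to one, it contains groups of total weight at least $3C_1L^dG^{1-d}$ which survive the first step of the second stage in both cubes. By \eqref{E:loss}, one of them survives to the end in both.
\end{proof}

\step{The Peierls Argument.}
We now prove Theorem \ref{T:1}. Let $\varepsilon>0$ be small, depending only on $d$. For $v\in\Z^d$ put $\Lambda_v=\frac L2v+[0,L)^d$, and consider those $v$ whose boxes of dimers lie in the system. Whenever the hubs of two neighbouring cubes intersect, \emph{mark} one common point for this pair.

Call $v$ \emph{fit} if its hub meets the hubs of all $2d$ neighbours, and $r$ is large enough for the estimates above to apply to $\Pi\cap\Lambda_v$. More precisely, we require that overflow and the failure of Lemma \ref{L:dyn} have total probability at most $\varepsilon/2$, with $|\mathcal J|\ge0.95\,\tau_K$. By Lemma \ref{L:hub} we can choose $L$, and then $p_0$, so that each $v$ is fit with probability at least $1-\varepsilon$ when $p<p_0$. Fitness is a finite-range function of $\Pi$. Note that $K$ is now fixed, so $2T\le\exp(Cp^{-1/d})$.

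Let $\bar\sigma_x=T^{-1}\int_0^T\sigma_x(t)\,dt$. Call a fit $v$ \emph{good} if, for every $\sigma$ compatible with the links touching its box, the values $\bar\sigma_x$ at its marked points are all at least $\frac12$ or all at most $-\frac12$. Given $\Pi$, this event depends only on those links.

Suppose $v$ is fit. By \eqref{E:cover} and Markov's inequality, the probability that one of its marked orphans is covered for more than a tenth of $[0,T]$ is at most $640\,d\kappa\lambda$. This is below $\varepsilon/2$ for small $\lambda$. Outside the exceptional events, Lemma \ref{L:dyn} and \eqref{E:actual} show that each marked orphan takes the common value of the hub for at least three quarters of $[0,T]$. Thus $v$ is good with probability at least $1-\varepsilon$, given $\Pi$ and all links not touching its box.

It follows that any $m$ indices, far enough apart, all fail to be good with probability at most $(2\varepsilon)^m$. The required separation depends only on $d$. Since $d\ge2$, the usual contour count shows that any two indices $v,v'$ are joined by a path of good indices with probability at least $\frac12$, once $\varepsilon$ is small.

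For each fit $v$ choose one of its marked points $x_v$. Consecutive indices on a good path share a marked point. So on the event just described, $\bar\sigma_{x_v}\bar\sigma_{x_{v'}}\ge\frac14$ for every compatible $\sigma$. Given the links, the conditional mean of $\bar\sigma_x\bar\sigma_y$ is nonnegative for all $x,y$, because cluster signs are independent. Each orphan equals $x_v$ for at most $2^d$ indices, and there are at least $c(n/(rL))^d$ indices. By time invariance and Jensen's inequality,
\[
\E\Big\langle\Big(\sum_x\sigma_x\Big)^2\Big\rangle\ge\E\,\mu\Big[\Big(\sum_x\bar\sigma_x\Big)^2\Big]\ge c\Big(\frac n{rL}\Big)^{2d}\ge c'p^2n^{2d}.
\]
This proves Theorem \ref{T:1}. \qed

\head{Conclusion.}
For weakly coupled spin-$\frac12$ dimers with any easy-axis anisotropy, every small concentration of vacancies produces N\'eel order in dimension $d\ge2$. The logarithm of the ordering temperature is of order $-p^{-1/d}$, as the classical percolation picture predicts, even though quantum pairing of the induced moments is taken fully into account.

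Two facts are responsible. The anisotropy makes orphans align sooner than they exchange spin, and this advantage survives every step of the decimation. The randomness of the sublattice signs prevents the orphans from cancelling in neutral groups. The second fact holds equally at the isotropic point, where a substitute for the first remains to be found.

\begin{thebibliography}{99}\itemsep0pt
\bibitem{Man} K.~Manabe, H.~Ishimoto, N.~Koide, Y.~Sasago and K.~Uchinokura, Phys. Rev. B \textbf{58} (1998) R575.
\bibitem{Az} M.~Azuma, Y.~Fujishiro, M.~Takano, M.~Nohara and H.~Takagi, Phys. Rev. B \textbf{55} (1997) R8658.
\bibitem{Oo} A.~Oosawa, T.~Ono and H.~Tanaka, Phys. Rev. B \textbf{66} (2002) 020405.
\bibitem{SK} E.~F.~Shender and S.~A.~Kivelson, Phys. Rev. Lett. \textbf{66} (1991) 2384.
\bibitem{SF} M.~Sigrist and A.~Furusaki, J. Phys. Soc. Jpn. \textbf{65} (1996) 2385.
\bibitem{Wes} S.~Wessel, B.~Normand, M.~Sigrist and S.~Haas, Phys. Rev. Lett. \textbf{86} (2001) 1086.
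\bibitem{Ya} C.~Yasuda, S.~Todo, M.~Matsumoto and H.~Takayama, arXiv:cond-mat/0101337.
\bibitem{RH} T.~Roscilde and S.~Haas, arXiv:cond-mat/0507157.
\bibitem{II} M.~Imada and Y.~Iino, J. Phys. Soc. Jpn. \textbf{66} (1997) 568.
\bibitem{TS} F.~D.~Timkovskii and A.~V.~Syromyatnikov, arXiv:2005.04407.
\bibitem{Yar} D.~A.~Yarotsky, J. Math. Phys. \textbf{45} (2004) 2134.
\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb and B.~Simon, J. Stat. Phys. \textbf{18} (1978) 335.
\bibitem{KL} R.~Koteck\'y and B.~Lees, arXiv:1605.06279.
\bibitem{MSe} A.~Mishra and A.~Senthilkumar, arXiv:2612.23527.
\bibitem{CKP} M.~Campanino, A.~Klein and J.~F.~Perez, Commun. Math. Phys. \textbf{135} (1991) 499.
\bibitem{AKN} M.~Aizenman, A.~Klein and C.~M.~Newman, in \textit{Phase Transitions: Mathematics, Physics, Biology}, ed. R.~Koteck\'y (World Scientific, 1993).
\bibitem{MDH} S.-K.~Ma, C.~Dasgupta and C.-K.~Hu, Phys. Rev. Lett. \textbf{43} (1979) 1434.
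\bibitem{BL} R.~N.~Bhatt and P.~A.~Lee, Phys. Rev. Lett. \textbf{48} (1982) 344.
\bibitem{WFSL} E.~Westerberg, A.~Furusaki, M.~Sigrist and P.~A.~Lee, Phys. Rev. Lett. \textbf{75} (1995) 4302.
\bibitem{Liu} L.~Liu, H.~Shao, Y.-C.~Lin, W.~Guo and A.~W.~Sandvik, arXiv:1804.06108.
\bibitem{AN} M.~Aizenman and B.~Nachtergaele, Commun. Math. Phys. \textbf{164} (1994) 17.
\bibitem{Ue} D.~Ueltschi, J. Math. Phys. \textbf{54} (2013) 083301.
\bibitem{GK} H.-O.~Georgii and T.~K\"uneth, J. Appl. Probab. \textbf{34} (1997) 868.
\bibitem{BU} J.~E.~Bj\"ornberg and D.~Ueltschi, arXiv:1501.02109.
\bibitem{GW} M.~X.~Goemans and D.~P.~Williamson, SIAM J. Comput. \textbf{24} (1995) 296.
\bibitem{MSi} L.~M\'enard and A.~Singh, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016) 1189.
\bibitem{TW} D.~Toussaint and F.~Wilczek, J. Chem. Phys. \textbf{78} (1983) 2642.
\end{thebibliography}

\end{document}
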